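\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\Ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Smooth unstable Jacobians and entropy rigidity]{Anosov flows with smooth unstable Jacobian and entropy rigidity in every dimension}
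\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $C^\infty$ transitive Anosov flows, in any dimension, whose SRB measure is the equilibrium state of a smooth potential. The basic example is a flow for which volume has maximal entropy. We prove that every such flow preserves, over an open dense set, a smooth flag of distributions whose successive quotients are purely contracted or purely expanded. We then show that if the flow is the geodesic flow of a reversible Finsler metric on a manifold of dimension at least three, then up to a finite cover it is smoothly conjugate to the geodesic flow of a locally symmetric space. This extends Katok's entropy conjecture, recently proved by OpenAI in negative curvature, from the zero potential to all smooth potentials, and from negatively curved Riemannian metrics to all reversible Finsler metrics with Anosov geodesic flow. In particular, a closed negatively curved manifold of dimension at least three is locally symmetric as soon as the mean curvature of its horospheres is a smooth function.
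\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Statement of the results}

Throughout, smooth means $C^\infty$, and $X^t$ is a smooth transitive Anosov flow on a closed connected manifold $M$. Its generator is $X$, its strong bundles are $E^s$ and $E^u$, and its weak bundles are $E^{0s}$ and $E^{0u}$. Let $\phi^u$ be the rate of expansion of volume in $E^u$. The SRB measure $m$ is the equilibrium state of $-\phi^u$. It is the invariant volume whenever there is one.

In general $\phi^u$ is only H\"older continuous. We ask when $m$ is also the equilibrium state of a \emph{smooth} function. For the zero function this is the entropy rigidity problem.

\begin{theorem}\label{thm_main}
Let $N$ be a closed connected manifold, $\dim N\ge3$, with a smooth reversible Finsler metric whose geodesic flow is Anosov. The following are equivalent.
\begin{enumerate}
\item The Liouville measure is the measure of maximal entropy.
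\item The Liouville measure is the equilibrium state of some smooth function on the unit tangent bundle $SN$.
\item The geodesic flow of a finite cover of $N$ is smoothly conjugate to the geodesic flow of a closed locally symmetric space of negative curvature.
\end{enumerate}
If the metric is Riemannian, these conditions hold if and only if it is locally symmetric.
\end{theorem}

For Finsler metrics, conjugacy cannot be improved to isometry. Composing a locally symmetric Hamiltonian with a homogeneous symplectomorphism, close to the identity and commuting with the flip, usually gives a non-Riemannian metric with a conjugate flow.

The first half of the proof applies to all transitive Anosov flows. It needs no contact form, no invariant volume and no bunching.

\begin{theorem}\label{thm_flag}
Assume that the SRB measure of $X^t$ is the equilibrium state of a smooth function. Then there are an open dense invariant set $U\subset M$ and smooth invariant distributions
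$$
\R X=F_0\subset F_1\subset\dots\subset F_l=TM
$$
over $U$ such that, for each $i$, either $F_i\subset F_{i-1}+E^s$ or $F_i\subset F_{i-1}+E^u$. Conversely, if such a flag exists over all of $M$, then the SRB measure is the equilibrium state of a smooth function.
\end{theorem}

Long flags do occur. Consider de la Llave's skew products $(z,w)\mapsto(Az,Bw+f(z))$ on $\T^2\times\T^2$, where $A$ and $B$ are hyperbolic automorphisms~\cite{dlL}. Their suspensions have volume as the measure of maximal entropy, but for generic $f$ neither weak bundle is smooth.

Katok proved entropy rigidity for negatively curved surfaces and conjectured it in all dimensions~\cite{Kat}. Local results are due to Flaminio~\cite{Fla} and Humbert~\cite{Hum}. The conjecture was settled in a recent preprint of OpenAI~\cite{OAI}, which proves that (1) implies local symmetry for Riemannian metrics of negative curvature. In Theorem~\ref{thm_main}, condition (2) is new even for those metrics, and the statement about (1) is new for Anosov Riemannian metrics and for Finsler metrics.

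For flows on $3$-manifolds, Foulon~\cite{Fou} treated the contact case and conjectured that a flow whose volume has maximal entropy is always algebraic. Gogolev~\cite{Gog} proved this for $C^7$ flows, completing an approach of De Simoi, Leguil, Vinhage and Yang~\cite{DSLVY}. He deduced that an area-preserving Anosov diffeomorphism of $\T^2$ is smoothly conjugate to a linear one if the logarithm of its unstable Jacobian is cohomologous to a smooth function. Both statements now have counterparts in higher dimension.

\begin{corollary}\label{cor_geo}
Let $N$ be as in Theorem~\ref{thm_main}.
\begin{enumerate}
\item If a smooth time change of the geodesic flow has its invariant volume as the measure of maximal entropy, then up to a finite cover it is smoothly conjugate to a locally symmetric geodesic flow.
\item If $N$ is Riemannian and the mean curvature of horospheres is cohomologous to a smooth function on $SN$, then $N$ is locally symmetric.
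\end{enumerate}
\end{corollary}

When the mean curvature is constant and $N$ is negatively curved, part (2) is the theorem of Foulon and Labourie~\cite{FL}, combined with~\cite{BFL,BCG}.

\begin{corollary}\label{cor_irr}
Assume that neither $E^s$ nor $E^u$ has a proper nonzero continuous invariant subbundle over an open dense invariant set. Then the SRB measure is the equilibrium state of a smooth function if and only if $E^{0s}$ or $E^{0u}$ is smooth on $M$.
\end{corollary}

\subsection*{Organization}

Section~2 collects estimates along leaves and facts about algebraic hulls and geodesic flows. Section~3 contains the main analytic result, Proposition~\ref{prop_sandwich}. It places a smooth bundle between a bundle that is smooth along unstable leaves and a larger invariant one that is smooth along stable leaves. Section~4 derives the flag, and shows that a geodesic flow as in (2) has either a smooth splitting or a certain flat foliation. Section~5 excludes that foliation. The theorems and corollaries are deduced in Section~6. Two calculus lemmas are proved in the appendix.

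\subsection*{Comments}

The decisive obstruction in~\cite{Gog} is quadratic in the Anosov cocycle. Informally, it is the irregularity of $E^s$ multiplied by the irregularity of $E^u$. Proposition~\ref{prop_sandwich} came from looking for a version of this fact that does not depend on the dimension.

No result of~\cite{OAI} is used, but several of the ideas below appear there first. These are the normalized volumes of Lemma~\ref{lemma_sync} and affine families containing them, the alternative between a finite-dimensional algebra of formal symmetries and a flat connection on mixed directions, and the exclusion of mixed rectangles by interpolation and the geometry at infinity. Sections~4 and~5 follow the same plan. There are two main differences. The structures in~\cite{OAI} are formal, and are built from normal forms at Lyapunov regular points, whereas Proposition~\ref{prop_sandwich} gives smooth bundles on an open set for any Anosov flow. Also, the algebraic step in~\cite{OAI} uses a trace identity supplied by the equality of entropies. We use Gabber's theorem instead, and we allow flats on which $d\alpha\neq0$. This is what admits arbitrary smooth potentials.

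The study of invariant structures through their local symmetries comes from Gromov~\cite{Gro} and Benoist, Foulon and Labourie~\cite{BFL}. Section~3 borrows Siegel's counting argument, Pliss's selection of good times and the Nash--Moser scheme.

We do not treat non-reversible metrics or general contact flows, and all arguments need infinitely many derivatives. We do not know whether one can always take $U=M$ in Theorem~\ref{thm_flag}.

\section{Preliminaries}

We refer to~\cite{FH} for standard facts on Anosov flows. Fix a smooth metric and $\lambda>0$ such that $DX^t|E^s$ and $DX^{-t}|E^u$ have norm at most $e^{-\lambda t}$ for $t\ge0$. Then all derivatives of positive order of $X^{-t}$ along strong unstable leaves are $O(e^{-\lambda t})$. Put $T=TM/\R X=E^s\oplus E^u$, $d_s=\rk E^s$ and $d_u=\rk E^u$. By transitivity every nonempty open invariant set is dense. We call such a set \emph{large}.

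A \emph{cocycle} is a smooth Euclidean vector bundle $V\to M$ with a smooth flow $\cA^t$ of linear automorphisms covering $X^t$. We choose $\Lambda>0$ with $\|\cA^t\|\le e^{\Lambda|t|}$. A continuous section or subbundle is \emph{$u$-smooth} if it is smooth along weak unstable leaves, with uniform bounds on the derivatives of each order. The term \emph{$s$-smooth} is defined likewise. For example, $E^u$ is $u$-smooth. Journ\'e's theorem~\cite{Jou} says that a function which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth.

\subsection{Synchronization}

Two H\"older functions have the same equilibrium state exactly when their difference is cohomologous to a constant. So $m$ is the equilibrium state of a smooth function if and only if
\begin{equation}\label{eq_hyp}
\phi^u=\psi+Xu,\qquad \psi\text{ smooth},\quad u\text{ H\"older}.
\end{equation}

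\begin{lemma}\label{lemma_sync}
Assume~\eqref{eq_hyp}. Let $V$ be the tensor product of $\Ext^{d_u}T$ with the orientation line bundle of $E^u$, and let $\cA^t=\exp(-\int_0^t\psi\circ X^s\,ds)\,\Ext^{d_u}DX^t$. There are an invariant $u$-smooth section $v$ of $V$ spanning $\Ext^{d_u}E^u$ and an invariant $s$-smooth section $\omega$ of $V^*$ with $\omega(v)=1$.
\end{lemma}

\begin{proof}
Let $v$ be $e^u$ times the unit multivector of $E^u$, and let $\omega$ be the $d_u$-form with kernel $E^s$ and $\omega(v)=1$. Both are continuous and invariant. The line $\R v$ is $u$-smooth, hence so is $f=X\log|v|$. For $x,y$ on one strong unstable leaf,
$$
\log|v(y)|-\log|v(x)|=\int_0^\infty\big(f(X^{-t}y)-f(X^{-t}x)\big)\,dt,
$$
and the integral can be differentiated in $y$ to all orders. The same argument with time reversed applies to $\omega$.
\end{proof}

\subsection{Estimates along leaves}

We write $\|\cdot\|_k$ for the $C^k$ norm. On a fixed ball we have the convexity inequality $\|f\|_j\le C\|f\|_0^{1-j/k}\|f\|_k^{j/k}$.

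Let $Z_0$ be a finite subset of the open unit ball on which no nonzero polynomial of degree less than $k$ vanishes. Suppose that $Z\subset B_r$ has a point within $cr$ of each point of $rZ_0$, where $c=c(Z_0,k)$ is small. Comparing $f$ with its Taylor polynomial gives
\begin{equation}\label{eq_interp}
\max_{j\le k}\,r^j\sup_{B_r}|D^jf|\le C\Big(\sup_Z|f|+r^k\sup_{B_r}|D^kf|\Big).
\end{equation}
In particular this holds for every $c_kr$-dense set $Z\subset B_r$.

The next lemma is proved in the appendix. Its point is that $\Lambda_1$ does not depend on $k$.

\begin{lemma}\label{lemma_tame}
For every cocycle there is $\Lambda_1$ with the following property. Let $c$ be a smooth map from a Euclidean unit ball to a strong unstable leaf, with image of leaf diameter at most $D$. Let $w$ be a smooth section along $c$. If $t\ge0$ and $\|X^{-t}\circ c\|_k\le A$, then
$$
\|c\|_k\le Ce^{\Lambda_1t},\qquad \|w\|_k\le Ce^{\Lambda_1t}\|\cA^{-t}w\|_k,
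$$
where $C=C(k,A,D)$. The same bounds hold for $X^\theta c$ and $\cA^\theta w$ if $\theta$ is a function on the ball with $\|\theta\|_k\le A$.
\end{lemma}

Let $B^u(q)$ be the strong unstable ball about $q$ of a fixed small radius. For a smooth section $w$ over $B^u(q)$, let $w_{(j)}$ be the restriction of $\cA^jw$ to $B^u(X^jq)$. With norms defined by covariant derivatives, the chain rule gives
$$
\|w_{(j+1)}\|_k\le e^{\Lambda-k\lambda}\|w_{(j)}\|_k+C_k\|w_{(j)}\|_{k-1}.
$$
By convexity, for large $k$ the right side is at most $e^{-3\Lambda}\|w_{(j)}\|_k+C_k\|w_{(j)}\|_0$. Hence, for large $k$ and integers $t\ge t_0$,
\begin{equation}\label{eq_cone}
\|w_{(t)}\|_k\le e^{-3\Lambda(t-t_0)}\|w_{(t_0)}\|_k+C_k\sum_{t_0\le j<t}e^{-3\Lambda(t-j)}\|w_{(j)}\|_0.
\end{equation}

\begin{lemma}\label{lemma_blowup}
Let $\rho_n\to0$, and let $w_n$ be a smooth section of a cocycle over the strong unstable ball of radius $\rho_n$ about $q_n$. Assume that $|w_n(q_n)|\ge\rho_n$ and $\|w_n\|_k\le C_k\rho_n^{-k-1}$ for all $k$. Then there are $t_n\to\infty$ and $a_n$, with $t_n\le C|\log\rho_n|$ and $a_n\ge\rho_n^C$, such that a subsequence of the sections $a_n^{-1}\cA^{t_n}w_n$ over $B^u(X^{t_n}q_n)$ converges smoothly to a nonzero section over a strong unstable ball.
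\end{lemma}

\begin{proof}
Drop the index $n$ and put $s=|\log\rho|$ and $t_0=\lceil s/\lambda\rceil$. The derivatives of positive order of $X^{-t_0}$ on $B^u(X^{t_0}q)$ are $O(\rho)$, so $\|w\circ X^{-t_0}\|_k\le C_k\rho^{-1}$. Lemma~\ref{lemma_tame} gives $\|w_{(t_0)}\|_k\le C_ke^{C's}$, with $C'$ independent of $k$.

Put $b_j=\|w_{(j)}\|_0$, so that $b_je^{2\Lambda j}\ge e^{\Lambda j-s}$. Choose $t\in[t_0,Cs]$ maximizing $b_te^{2\Lambda t}$. If $C$ is large, this maximum exceeds $e^{C's+2\Lambda t_0}$. Also $b_j\le b_te^{2\Lambda(t-j)}$ for $t_0\le j\le t$. So~\eqref{eq_cone} gives $\|w_{(t)}\|_k\le C_kb_t$. Take $a=b_t$ and apply the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{lemma}\label{lemma_global}
If $E^{0s}$ is smooth on a large set, then it is smooth on $M$. The same holds for $E^{0u}$.
\end{lemma}

\begin{proof}
Let $\ell\subset\Ext^{d_u}T^*$ be the line of forms with kernel $E^s$. Choose $q$ with dense forward orbit such that $\ell$ has a smooth nowhere vanishing section $w$ over $B^u(q)$. Since $\ell$ is H\"older, bounded distortion gives $\|w_{(j)}\|_0\le Ce^{\Lambda(t-j)}\inf|w_{(t)}|$ for $j\le t$. By~\eqref{eq_cone}, $\|w_{(t)}\|_k\le C_k\inf|w_{(t)}|$. Thus $\ell$ is uniformly smooth along a dense family of unstable balls, and by continuity along all of them. It is also $s$-smooth, so Journ\'e's theorem applies.
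\end{proof}

\subsection{Algebraic hulls}\label{subsec_hull}

Let $\mathrm{Fr}^k\to M$ be the bundle of $k$-jets of charts of the local orbit spaces. Its structure group is real algebraic, and the flow acts on it. A \emph{structure of order $k$} is a smooth flow-invariant equivariant map from $\mathrm{Fr}^k$, restricted to a large set, to a smooth real algebraic variety on which the structure group acts algebraically. Smooth invariant tensors and smooth invariant subbundles of tensor bundles of $T$ are structures of order one. The $i$-jet of a structure of order $k$ is a structure of order $k+i$.

Among the smooth invariant reductions of $\mathrm{Fr}^k$ to algebraic subgroups, over large sets, choose one, $P_k$, whose group $G_k$ is minimal. This is the smooth algebraic hull; see~\cite[Chapter~6]{Fer}. Its basic property is that
\begin{equation}\label{eq_hull}
\text{every structure of order $k$ is constant on $P_k$, where both are defined.}
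\end{equation}
Indeed, by Rosenlicht's stratification and transitivity, over a large set the structure maps $P_k$ into one $G_k$-orbit. A level set is then a reduction, so by minimality the orbit is a point. By Chevalley's theorem, $P_k$ is itself a level set of a structure $s_k$.

For $q$ in the domain of $P_1$, the frames in $P_1$ identify $G_1$ with a group $G(q)\subset GL(T_q)$. Every $G(q)$-invariant subspace of $T_q$ extends to a smooth invariant subbundle over that domain. If $q$ is periodic, the derivative of the return map lies in $G(q)$.

\subsection{Anosov geodesic flows}

Let $N$ be as in Theorem~\ref{thm_main}, with universal cover $\widetilde N$. The geodesic flow is the Reeb flow of the Hilbert form $\alpha$. The flip $\iota(z)=-z$ reverses both $X$ and $\alpha$. The following lemma is classical for Riemannian metrics; see~\cite{Kli}.

\begin{lemma}\label{lemma_boundary}
The space $\widetilde N$ is Gromov hyperbolic. The endpoint map $z\mapsto(z^-,z^+)$ is a homeomorphism from the orbit space of $S\widetilde N$ onto the set of pairs of distinct boundary points. The weak stable and weak unstable leaves are the fibres of $z^+$ and $z^-$, and they project diffeomorphically onto $\widetilde N$.
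\end{lemma}

\begin{proof}
By~\cite{PP}, there are no conjugate points and both weak bundles are transverse to the fibres of $SN\to N$. So geodesics of $\widetilde N$ minimize, and a normal Jacobi field with $J(0)=0$ satisfies $|J(t+s)|\ge ce^{\lambda s}|J(t)|$ for large $t$ and all $s\ge0$. Radial projection onto spheres therefore contracts exponentially. Geodesic rays diverge exponentially, which implies hyperbolicity~\cite[III.H.1.26]{BH}.

By transversality and completeness, the projection of a weak leaf to $\widetilde N$ is a covering, hence a diffeomorphism. Distinct rays from one point have distinct endpoints, so the leaf is a whole fibre. If two geodesics $\gamma_1,\gamma_2$ stay at bounded distance, then the middle of the segment from $\gamma_1(-t)$ to $\gamma_2(t)$ is exponentially close to both, so they coincide. Finally, the endpoint map is continuous, proper and onto in every proper hyperbolic geodesic space.
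\end{proof}

Fix $q\in S\widetilde N$ and let $x\in W^s(q)$, $y\in W^u(q)$. If $x^-\ne y^+$, then $W^s(y)\cap W^{0u}(x)$ is a single point $[x,y]$. Define the continuous function $\Delta$ by
$$
[x,y]\in X^{\Delta(x,y)}W^u(x).
$$

\begin{lemma}\label{lemma_Delta}
If $y\neq q$ is fixed and $x$ leaves every compact subset of $W^s(q)$, then $\Delta(x,y)\to+\infty$. If $(x,y)$ tends to a pair with $x^-=y^+$, then $\Delta(x,y)\to-\infty$.
\end{lemma}

\begin{proof}
Fix $o\in\widetilde N$ and put $b^\pm(z)=\lim_{t\to\infty}(d(o,\gamma_z(\pm t))-t)$. Then $b^+$ is constant on strong stable leaves, $b^-$ is constant on strong unstable leaves, and $b^-\circ X^t=b^--t$. Hence $b=b^++b^-$ satisfies
$$
\Delta(x,y)=b(x)+b(y)-b(q)-b([x,y]).
$$
Up to a bounded error, $b(z)$ is twice the Gromov product of $z^-$ and $z^+$. In the first case $x^-\to q^+=x^+$, so $b(x)\to\infty$, while $b([x,y])$ stays bounded because $q^+\ne y^+$. In the second case only $b([x,y])$ tends to infinity.
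\end{proof}

\begin{theorem}[Benoist--Foulon--Labourie~\cite{BFL}]\label{thm_BFL}
Let $X^t$ be a smooth contact Anosov flow on a closed connected manifold, with $E^s$ and $E^u$ smooth. There is a closed $1$-form $\theta$ with $1+\theta(X)>0$ such that, up to finite covers, the flow of $X/(1+\theta(X))$ is smoothly conjugate to the geodesic flow of a closed locally symmetric space of negative curvature.
\end{theorem}

\section{Smooth intermediate subbundles}

\begin{proposition}\label{prop_sandwich}
Let $K$ be an invariant $s$-smooth subbundle of a cocycle $V$, and let $L\subset K$ be a nonzero $u$-smooth subbundle. Then over some large set there is a smooth invariant subbundle $H$ with $L\subset H\subset K$.
\end{proposition}

We begin with a reduction. An \emph{unstable disc} is a small open disc in a strong unstable leaf. Let $l$ be the greatest rank of a smooth subbundle of $K$ over an unstable disc. It suffices to find a smooth subbundle of $K$ of rank $l$ over one open subset of $M$. Indeed, by maximality such subbundles contain $L$ and agree on overlaps, so they glue to an invariant bundle over a large set.

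The contractions of a nonzero $l$-vector with $(l-1)$-covectors span a space of dimension at least $l$. Those of two independent $l$-vectors span a space of dimension greater than $l$. So we may replace $V$ and $K$ by $\Ext^lV$ and $\Ext^lK$, and assume the following.

\begin{itemize}
\item[$(*)$] $K$ has a nowhere vanishing smooth section $w$ over the closure of an unstable disc $D^u$, and $\Ext^2K$ has no nonzero smooth section over any unstable disc.
\end{itemize}
We must find a smooth line subbundle of $K$ over an open set.

Take a small transversal $\cT$ and an orthonormal trivialization of $V$ over it. The weak foliations cut $\cT$ in \emph{$u$-plaques} and \emph{$s$-plaques}. In suitable coordinates $(x,y)\in\R^{d_s}\times\R^{d_u}$ these are graphs $x=g(y)$ and $y=g(x)$, with $|Dg|\le1/10$ and uniformly bounded higher derivatives. We arrange that $Dg=0$ at the origin for the two plaques through it. We work near the origin. Sections are moved between a plaque and a nearby strong leaf by the cocycle, without further mention.

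A $u$-plaque $W$ has \emph{age at most $t$} if its projection along the flow to a local strong unstable leaf lies in $X^{t'}D^u$ for some $t'\in[0,t]$. It then carries the section $w_W=\cA^{t'}w$. By $(*)$, the line field $\ell_W=\R w_W\subset K$ does not depend on $t'$. Transporting the orthogonal projection onto $\R w$ gives a projection $P_W$ onto $\ell_W$, in general not orthogonal.

Weak stable leaves are dense, so for some $R$ every set $\bigcup_{|s|\le R}X^sW^s_R(q)$ meets the middle half of $D^u$. Flowing a stable disc of radius $\delta$ backwards, we see that every $\delta$-ball in $\cT$ meets a $u$-plaque of age at most $C_0|\log\delta|$, provided $\delta$ is small. Let $\cG^u(\delta)$ be the family of $u$-plaques of age at most $C_0|\log\delta|$. Lemma~\ref{lemma_tame}, applied to $V$ and $\operatorname{End}V$, gives an integer $\beta\ge1$ such that
\begin{equation}\label{eq_T}
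\|w_W\|_k+\|P_W\|_k\le C_k\delta^{-\beta},\qquad |w_W|\ge\delta^\beta
\qquad\text{for all }k\text{ and }W\in\cG^u(\delta).
\end{equation}

\begin{lemma}\label{lemma_siegel}
There are balls $B_n\subset\cT$ of radii $r_n\to0$ and polynomial sections $\Phi_n$ such that on $2B_n$
$$
\tfrac12\le|\Phi_n|\le2,\qquad |D^k\Phi_n|\le r_n^{-k}\quad(k\ge1),\qquad \dist(\Phi_n,K)\le r_n^n.
$$
\end{lemma}

\begin{proof}
Let $\theta\le1/2$ be a H\"older exponent of the splitting. Fix an integer $e$ with $\theta e-2\beta>2n$, and then $d$ so large that
$$
(\rk V-1)\binom{d+e+d_s}{d_s}\binom{d+e+d_u}{d_u}<\rk V\binom{d+d_s}{d_s}\binom{d+d_u}{d_u}.
$$
In the unit balls of $\R^{d_s}$ and $\R^{d_u}$ choose sets $Z_s$ and $Z_u$, of minimal cardinality, which determine polynomials of degree at most $d+e$. Magnify the coordinates by $1/r$, where $r$ is small. The constants below do not depend on $r$.

For each $x\in Z_s$ choose a plaque $W_x\in\cG^u(r^2)$ passing within $r$ of $(x,0)$. Consider the polynomial sections $\Phi$ of degree at most $d$ in $x$ and at most $d$ in $y$. Require that $\Phi\in\ell_{W_x}$ at the point of $W_x$ over $y$, for all $x\in Z_s$ and $y\in Z_u$. These are fewer linear conditions than unknowns. So there is a solution whose maximum on the unit ball is $1$.

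A magnified $u$-plaque at bounded distance from the origin is a graph with $|D^jg|\le Cr^{\theta j}$ for $j\ge1$. When $\Phi(g(y),y)$ is differentiated $j$ times, at least $j-d$ derivatives fall on $g$. So its $j$-th derivative is $O(r^{\theta(j-d)})$. The $i$-th derivative of $P_{W_x}$ is $O(r^{i-2\beta})$. Hence the derivative of order $d+e+1$ of $(1-P_{W_x})\Phi$ along $W_x$ is $O(r^{\theta e-2\beta})$. This function vanishes over $Z_u$, so by~\eqref{eq_interp} it is $O(r^{\theta e-2\beta})$ for $|y|\le4$. In particular $\Phi$ is that close to $K$ along each $W_x$.

Now take any $s$-plaque meeting the ball of radius $2$. Since $K$ is $s$-smooth, the same computation bounds the derivative of order $d+e+1$ of the component of $\Phi$ orthogonal to $K$. That component is $O(r^{\theta e-2\beta})$ where the plaque crosses the $W_x$, and the $x$-coordinates of the crossings tend to $Z_s$ as $r\to0$. By~\eqref{eq_interp}, $\dist(\Phi,K)=O(r^{\theta e-2\beta})$ on the whole ball of radius $2$.

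Return to the original coordinates. Take $r$ small, put $r_n=r^2$, and centre $B_n$ at a point where $|\Phi|=1$.
\end{proof}

In the rest of this section a sequence is \emph{negligible} if it is $O(r_n^a)$ for every $a$.

\begin{lemma}\label{lemma_coercive}
For every $A$, the supremum of $\dist(\Phi_n,\ell_W)$ over $W\in\cG^u(r_n^A)$ and over the points of $W\cap B_n$ is negligible.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there are such plaques $W_n$ and points $q_n$ with $|\Phi_n\wedge w_{W_n}|(q_n)\ge r_n^C$. By~\eqref{eq_T}, Lemma~\ref{lemma_blowup} applies to $\Phi_n\wedge w_{W_n}$, with $\rho_n$ a fixed power of $r_n$. The distance from these sections to $\Ext^2K$ is negligible. The operators $a_n^{-1}\cA^{t_n}$ multiply it by at most a fixed power of $1/r_n$. So the limit is a nonzero smooth section of $\Ext^2K$, contrary to $(*)$.
\end{proof}

\begin{lemma}\label{lemma_seed}
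There is a nowhere vanishing smooth section $w'$ of $V$ over the closure of a stable disc $D^s$ with the following property. If $q\in D^u$, $t\in\R$ and $X^tq\in D^s$, then $w'(X^tq)$ is proportional to $\cA^tw(q)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lemma_blowup}, for the reversed flow and $\rho_n=r_n^2$, to $\Phi_n$ on the $s$-plaque through the centre of $B_n$. We obtain stable discs $D_n\to D$ and sections $w_n'=a_n^{-1}\cA^{-t_n}\Phi_n\to w'\neq0$. Let $D^s$ be a disc, relatively compact in $D$, on whose closure $w'$ does not vanish.

Let $q$ and $t$ be as in the statement. By transversality there are $q_n\to q$ in $D^u$ and $t_n'\to t$ with $z_n=X^{t'_n}q_n\in D_n$. The point $X^{t_n}z_n$ projects to a point of $B_n$. Since $t_n\to\infty$, the $u$-plaque of that point has age at most $t_n+O(1)=O(|\log r_n|)$. By Lemma~\ref{lemma_coercive}, the distance from $w_n'(z_n)$ to the line spanned by $\cA^{t_n'}w(q_n)$ is negligible. Pass to the limit.
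\end{proof}

Use $w'$ and the reversed flow to define families $\cG^s(\delta)$ of $s$-plaques, with line fields $\ell_W$ and projections $P_W$. After increasing $\beta$, they also satisfy~\eqref{eq_T}. Let $\cG(\delta)=\cG^u(\delta)\cup\cG^s(\delta)$. We use the same symbol for the union of these plaques. By Lemma~\ref{lemma_seed} the line fields agree at all crossings. So the \emph{orthogonal} projection $\Pi$ onto $\ell_W$ is a well-defined matrix function on $\bigcup_\delta\cG(\delta)$. We will show that it extends smoothly to a ball.

We need a discrete form of Journ\'e's theorem, proved in the appendix.

\begin{lemma}\label{lemma_journe}
For each $k\ge2$ there are $c,C>0$ with the following property. Let $B$ be a ball with centre $z_0$ and radius $\eta\le c$. Let $f$ be a function on $\cG(\delta)\cap B$ whose $C^k$ norm along every plaque of $\cG(\delta)$ is at most $A$. Then there is a polynomial $Q$ of degree less than $k$ with
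$$
\|Q\|_{C^k(B)}\le CA\eta^{-k},\qquad |f(z)-Q(z)|\le CA\eta^{-k}(|z-z_0|+\delta)^{k-1}\quad\text{on }\cG(\delta)\cap B.
$$
\end{lemma}

Let $A_k(\delta,B)\ge1$ be the supremum of the $C^k$ norms of $\Pi$ along the plaques of $\cG(\delta)$ within $B$. It is finite by~\eqref{eq_T}. Fix $R_k$ so large that~\eqref{eq_interp}, for orders up to $2k$, applies to $10\delta$-dense subsets of balls of radius at least $R_k\delta/2$.

\begin{lemma}\label{lemma_step}
For each $k\ge2$ there is $c>0$ with the following property. Let $B$ have centre $z_0$ and radius $\eta\le c$, let $A=A_k(\delta,B)$, and assume that
$$
\eps:=A\eta^{-k}\delta^{k-1-2\beta}\le c.
$$
Let $Q$ be the polynomial given by Lemma~\ref{lemma_journe} for $\Pi$. Then, in $B(z_0,R_k\delta)$ and along every plaque of the finer family $\cG(\delta^2)$,
$$
\delta^i|D^i(\Pi-Q)|\le C_{k,i}\,\eps,\qquad \delta^i|D^i\Pi|\le C_{k,i}\qquad\text{for all }i\ge0.
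$$
\end{lemma}

\begin{proof}
We work in $B(z_0,2R_k\delta)\subset B$. On $\cG(\delta)$ we have $|\Pi-Q|\le C\eps\delta^{2\beta}$. Also $\Pi\Pi^*=\Pi$ and $\tr\Pi=1$. By~\eqref{eq_interp}, the polynomial $Q$ is bounded and the polynomials $QQ^*-Q$ and $\tr Q-1$ are $O(\eps)$. The same bounds hold for their rescaled derivatives $\delta^iD^i$.

Let $W\in\cG(\delta^2)$ and put $E=(1-P_W)Q$ on $W$. The crossings of $W$ with the plaques of $\cG(\delta)$ are $10\delta$-dense in $W$. At these points $E=(1-P_W)(Q-\Pi)=O(\eps)$ by~\eqref{eq_T}. For $i\ge k$,
$$
\delta^i|D^iE|\le C_{k,i}\,\delta^{k-2\beta}A\eta^{-k}\le C_{k,i}\,\eps.
$$
By~\eqref{eq_interp}, all rescaled derivatives of $E$ are $O(\eps)$ in $B(z_0,R_k\delta)$. The matrix $Z=Q-E=P_WQ$ has image in $\ell_W$. Therefore $\Pi=ZZ^*/\tr(ZZ^*)=Q+O(\eps)$, together with all rescaled derivatives.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_sandwich}]
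Put $\gamma=2\beta+3$ and $k_0=2\gamma$. For large $n$ let
$$
\delta_0=r_n^{2k_0},\qquad \delta_{j+1}=\delta_j^2,\qquad \eta_j=\delta_j^{1/k_0}.
$$
Let $B^{(0)}=\frac12B_n$, and obtain $B^{(j+1)}$ from $B^{(j)}$ by decreasing the radius by $\eta_j$. Since $\sum\eta_j\le2r_n^2$, all these balls contain $\frac13B_n$.

\smallskip
\noindent{\bfseries Step 1: }{\it The initial estimate.}
For $W\in\cG(\delta_0)$ put $E=(1-P_W)\Phi_n$. By Lemma~\ref{lemma_coercive}, $E$ is negligible at the crossings of $\cG(\delta_0)$ in $B_n$. Also $\|E\|_k\le C_k\delta_0^{-\beta}r_n^{-k}$ for every $k$. Apply~\eqref{eq_interp} on balls of radius $R_k\delta_0$, with $k$ arbitrarily large. It follows that each derivative of $E$ is negligible in $B^{(0)}$. Since $\Phi_n-E$ spans $\ell_W$, for large $n$ we get
$$
A_{k_0}(\delta_0,B^{(0)})\le Cr_n^{-k_0}\le\delta_0^{-\gamma}.
$$

\smallskip
\noindent{\bfseries Step 2: }{\it Induction on the scale.}
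Suppose that $A_{k_0}(\delta_j,B^{(j)})\le\delta_j^{-\gamma}$. Apply Lemma~\ref{lemma_step} at each point of $B^{(j+1)}$, with $k=k_0$ and $\eta=\eta_j$. This is allowed because $\eps\le\delta_j^{k_0-\gamma-2-2\beta}=\delta_j$. We obtain
$$
A_{k_0}(\delta_{j+1},B^{(j+1)})\le C\delta_j^{-\gamma-2-2\beta}=C\delta_j^{1-2\gamma}\le\delta_{j+1}^{-\gamma}.
$$
So the induction runs for all $j$ once $n$ is large. Fix such an $n$. The second estimate in Lemma~\ref{lemma_step} also gives, for every $k$,
\begin{equation}\label{eq_half}
A_k(\delta_{j+1},\tfrac13B_n)\le C_k\delta_j^{-k}=C_k\delta_{j+1}^{-k/2}.
\end{equation}

\smallskip
\noindent{\bfseries Step 3: }{\it Uniform bounds.}
Fix a large $k$ and a small $\eta$. By~\eqref{eq_half}, for $j\ge j_0(k)$ Lemma~\ref{lemma_step} applies at every $z_0\in\frac14B_n$, with $\delta=\delta_j$ and $\eps\le\delta_j^{k/3}$. Call the resulting polynomial $Q_j$. Then $Q_{j+1}-Q_j=O(\delta_j^{k/3})$ on $\cG(\delta_{j+1})\cap B(z_0,R_k\delta_{j+1})$. By~\eqref{eq_interp},
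$$
|D^i(Q_{j+1}-Q_j)(z_0)|\le C\delta_j^{k/3-2i}.
$$
So for $i\le k/7$ the derivatives $D^iQ_j(z_0)$ are bounded, uniformly in $j$ and $z_0$. Each plaque of $\bigcup_\delta\cG(\delta)$ belongs to $\cG(\delta_j)$ for all large $j$. If it passes through $z_0$, then along it $|D^i(\Pi-Q_j)(z_0)|\le C\delta_j^{k/3-i}$.

Since $k$ is arbitrary, $\Pi$ is uniformly smooth in $\frac14B_n$ along two dense families of plaques. It is therefore Lipschitz on a smaller ball, and its continuous extension is uniformly smooth along all plaques. By Journ\'e's theorem the extension is smooth. Its image lies in $K$ by continuity. Transporting this line field for a short time gives a smooth line subbundle of $K$ over an open subset of $M$.
\end{proof}

\section{Flags and flat pairs}

In this section we assume~\eqref{eq_hyp}. We write $U$ for a large set, which will be made smaller finitely many times.

\begin{proposition}\label{prop_levi}
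Let $p\in U$ be periodic.
\begin{enumerate}
\item The group $G(p)$ has a Levi subgroup that preserves $E^s_p$ and $E^u_p$.
\item Let $F'\subset F$ be the smooth invariant subbundles of $T$ defined by two $G(p)$-invariant subspaces with irreducible quotient. Then $F\subset F'+E^s$ on $U$, or $F\subset F'+E^u$ on $U$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $V$, $v$ and $\omega$ from Lemma~\ref{lemma_sync}. Apply Proposition~\ref{prop_sandwich} in $V\oplus\R$, with $K$ the graph of $\omega$ and $L=\R(v,1)$. Let $H_1$ be the projection of $H$ to $V$ and let $H_0=H\cap V$. We regard them as smooth invariant subbundles of $\Ext^{d_u}T$. They satisfy
$$
H_1=H_0\oplus\Ext^{d_u}E^u,
$$
and by~\eqref{eq_hull} both are preserved by $G(p)$.

Let $g\in G(p)$ be the semisimple part of the derivative of the return map. By Mostow's theorem~\cite{Mos}, $g$ lies in a Levi subgroup $G'$ of $G(p)$. Being reductive, $G'$ preserves a line complementary to $H_0$ in $H_1$. The eigenvalue of $g$ on this line is $\det(g|E^u)$. On $\Ext^{d_u}T_p$ this eigenvalue is simple, because all others have smaller modulus. So the line is $\Ext^{d_u}E^u_p$, and $G'$ preserves $E^u_p$. A $G'$-invariant complement to $E^u_p$ is $g$-invariant, hence equals $E^s_p$. This proves (1).

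The projection $\pi^u$ onto $E^u$ along $E^s$ preserves every continuous invariant subbundle over $U$, since it does so at periodic points. So it acts on $F/F'$. Its rank there is continuous and invariant, hence constant. The unipotent radical of $G(p)$ acts trivially on $F_p/F'_p$, so this is an irreducible $G'$-module. Since $\pi^u$ commutes with $G'$, it acts as $0$ or $1$.
\end{proof}

For the rest of the section $X^t$ is the geodesic flow of Theorem~\ref{thm_main}. We identify $T$ with $\ker\alpha$. The local orbit spaces carry the symplectic form $\Omega=d\alpha$, for which $E^s$ and $E^u$ are Lagrangian.

\begin{definition}
A \emph{flat pair} consists of nonzero smooth invariant subbundles $J^s\subset E^s$ and $J^u\subset E^u$ over a large set, with two properties. The sum $J^s\oplus J^u$ is integrable in the local orbit spaces. Its leaves carry a smooth invariant flat torsion-free connection for which $J^s$, $J^u$ and the restriction of $\Omega$ are parallel.
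\end{definition}

\begin{proposition}\label{prop_dichotomy}
Either $E^s$ and $E^u$ are smooth on $M$, or there is a flat pair.
\end{proposition}

We use Gabber's theorem~\cite{Gab}. Let $\mathcal D$ be a filtered ring such that $\gr\mathcal D$ is a commutative Noetherian $\mathbb Q$-algebra. Let $\mathcal M$ be a finitely generated $\mathcal D$-module with a good filtration. Then the radical of the annihilator of $\gr\mathcal M$ is closed under the Poisson bracket of $\gr\mathcal D$.

\begin{proof}[Proof of Proposition~\ref{prop_dichotomy}]
All vector fields and foliations in this proof live on local orbit spaces.

\smallskip
\noindent{\bfseries Step 1: }{\it Formal symmetries.}
Let $\mathcal R_k$ be the bundle of $k$-jets of vector fields $Y$ for which the Lie derivative $\mathcal L_Ys_k$ vanishes at the base point. Put $\mathcal R_0=T$. Lifting vector fields to frames identifies $\mathcal R_k$ with the tangent space of $P_k$, modulo the flow. Over large sets we have:
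\begin{enumerate}
\item[(a)] $\mathcal R_{k+1}$ projects onto $\mathcal R_k$;
\item[(b)] if $s$ is a structure of order $k$ and $j^{k+i}_qY\in \mathcal R_{k+i}$, then $j^i_q(\mathcal L_Ys)=0$.
\end{enumerate}
For (a), note that by~\eqref{eq_hull} the projection of $P_{k+1}$ lies in a right translate of $P_k$. It is open there, since $G_k$ is minimal and the image of $G_{k+1}$ has finite index in its Zariski closure. For (b), apply~\eqref{eq_hull} to $j^is$.

Let $U_\infty$ be the residual set on which (a) holds for all $k$. For $q\in U_\infty$, the space $\mathfrak L_q=\varprojlim \mathcal R_k(q)$ is the Lie algebra of formal vector fields preserving all the $s_k$. It maps onto each $\mathcal R_k(q)$.

The kernel $\fg_k\subset S^kT^*\otimes T$ of $\mathcal R_k\to \mathcal R_{k-1}$ is a structure of order one, so it is constant in the frames of $P_1$. Here $\fg_0=T$, and $\fg_1\subset\mathfrak{sp}(T)$ is the Lie algebra of $G(q)$. The flip permutes structures, so it preserves each $\mathcal R_k$ over a large set. It therefore preserves the foliations and Lie algebras built from the $\mathcal R_k$ below.

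\smallskip
\noindent{\bfseries Step 2: }{\it Infinite type gives an isotropic foliation.}
Suppose that infinitely many $\fg_k$ are nonzero. Fix $q\in U_\infty$. Let $\mathcal O$ be the ring of formal functions at $q$, and $\mathcal D$ the ring of differential operators over $\mathcal O$. Let $\mathcal M_k$ be the module of formal sections of $\mathcal R_k^*$. Its elements are the operators of order at most $k$ from vector fields to functions, modulo those that vanish on $\mathcal R_k$.

By (a), $\mathcal M_k\subset\mathcal M_{k+1}$. By (b), the derivatives of an operator vanishing on $\mathcal R_k$ vanish on $\mathcal R_{k+1}$. So $\mathcal M=\bigcup\mathcal M_k$ is a filtered quotient of $\mathcal D\otimes T_q^*$. In a local frame field of $P_1$,
$$
\gr\mathcal D=\mathcal O\otimes S(T_q),\qquad \gr\mathcal M=\mathcal O\otimes\bigoplus_k\fg_k^*.
$$
Let $\Xi\subset T^*_q\otimes\C$ be the support of the $S(T_q)$-module $\bigoplus\fg_k^*$. This module has infinite dimension, so $\Xi\ne\{0\}$. Let $\mathcal C\subsetneq T$ be the smooth invariant subbundle annihilated by $\Xi$. The degree one part of the radical of the annihilator of $\gr\mathcal M$ consists of the formal sections of $\mathcal C$. In degree one the Poisson bracket is the Lie bracket. By Gabber's theorem $\mathcal C$ is involutive at $q$. By continuity it is integrable.

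Let $0\neq\xi\in\Xi$. A nonzero functional on the fibre of $\bigoplus\fg_k^*$ at $\xi$ is a vector $\zeta\neq0$ with $\xi^k\otimes\zeta\in\fg_k\otimes\C$ for all $k$. Take $k=1$. An element of rank one in the symplectic algebra is a multiple of $\xi\otimes\xi^\sharp$, where $\xi^\sharp$ is the $\Omega$-dual of $\xi$. So $\xi\otimes\xi^\sharp\in\fg_1\otimes\C$.

By Proposition~\ref{prop_levi}(1), the graded module of a composition series of $T_q$ has the form $E\oplus E^*$. Every element of $\fg_1\otimes\C$ has even rank on it, and rank does not increase on passing to the graded module. So $\xi\otimes\xi^\sharp$ acts on it as zero. For $\xi,\eta\in\Xi$ it follows that
$$
0=\tr\big((\xi\otimes\xi^\sharp)(\eta\otimes\eta^\sharp)\big)=-\Omega(\xi^\sharp,\eta^\sharp)^2.
$$
Thus the $\Omega$-orthogonal $I$ of $\mathcal C$ is nonzero and isotropic. It is spanned by the Hamiltonian fields of the local first integrals of $\mathcal C$, and these fields commute. So $I$ is integrable. Declaring these fields parallel defines a canonical flat torsion-free connection on its leaves.

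\smallskip
\noindent{\bfseries Step 3: }{\it A finite-dimensional algebra along leaves.}
Put $\mathcal F=I$ in the case of Step~2, and $\mathcal F=T$ otherwise. We construct a smooth invariant bundle $\fa$ of finite-dimensional Lie algebras of germs of vector fields on the leaves of $\mathcal F$. It will be locally constant along each leaf, and its values will span $\mathcal F$.

If $\mathcal F=T$, then $\mathcal R_{k+1}\cong \mathcal R_k$ for some $k\ge1$. By (b), the map $\mathcal R_k\cong \mathcal R_{k+1}\to J^1\mathcal R_k$ is a linear connection. Its parallel sections are the $k$-jets of the vector fields preserving $s_k$. At points of $U_\infty$ every initial value has a formal parallel extension, so the connection is flat. Let $\fa$ consist of the germs of these fields.

If $\mathcal F=I$, let $\fa_q$ consist of the affine vector fields on the leaf of $q$ whose $1$-jet at $q$ is the restriction of an element of $\mathcal R_1(q)$ with value in $I_q$. This is a smooth bundle. For $q\in U_\infty$, the algebra $\mathfrak L_q$ preserves $I$ and its connection. So $\fa_q$ is the set of restrictions of those elements of $\mathfrak L_q$ that are tangent to the leaf. It follows that $\fa_q$ is a Lie algebra, and that the subbundle $\fa$ of the flat bundle of affine fields is parallel at $q$. By continuity both properties hold everywhere.

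In both cases the $1$-jets of the fields in $\fa$ come from $\mathcal R_1$ at every point. So these fields preserve $\Omega|\mathcal F$ and all smooth invariant subbundles of $\mathcal F$. Let $\fb$ be the last nonzero term of the derived series of the radical of $\fa$, or zero if $\fa$ is semisimple. Shrink $U$ so that it is invariant under the flip, and so that $\fb$ and the space $\mathcal B\subset\mathcal F$ of its values are smooth bundles.

\smallskip
\noindent{\bfseries Step 4: }{\it The case $\fb\neq0$.}
Since $\fb$ is locally constant along leaves, $\mathcal B\ne0$. The bundle $\mathcal B$ is tangent to the orbits of the abelian algebra $\fb$. These orbits carry the flat torsion-free connection whose parallel fields are the elements of $\fb$. For this connection $\Omega|\mathcal B$ and all smooth invariant subbundles of $\mathcal B$ are parallel. By Proposition~\ref{prop_levi}(2), an irreducible submodule of $\mathcal B_p$ defines such a subbundle inside $E^s$ or inside $E^u$. Its image under the flip lies in $\mathcal B$ and in the other strong bundle. These two subbundles form a flat pair.

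\smallskip
\noindent{\bfseries Step 5: }{\it The case $\fb=0$.}
Now $\fa$ is semisimple. Let $p\in U$ be periodic. The return map induces an automorphism $\Theta$ of $\fa_p$.

Suppose first that $\mathcal F=I$. In affine coordinates centred at $p$ the return map of the leaf is linear and hyperbolic. By Whitehead's first lemma, the common zeros of $\fa_p$ form a nonempty affine subspace of $I_p$. This subspace is invariant under the return map, so it contains the origin. But the values of $\fa_p$ at the origin span $I_p$, a contradiction.

So $\mathcal F=T$. By Whitehead's second lemma, the $2$-cocycle $\Omega_p$ on $\fa_p$ equals $\langle\zeta,[\cdot,\cdot]\rangle$ for a unique $\zeta\in\fa_p$, where $\langle\cdot,\cdot\rangle$ is the Killing form. The isotropy algebra $\fh$ of $p$ is the centralizer of $\zeta$, and $\Theta\zeta=\zeta$. Grade $\fa_p$ by the logarithms of the moduli of the eigenvalues of $\Theta$. The grading is given by an inner derivation, so its degree zero part $\fa^0$ contains a Cartan subalgebra. Since $\Theta$ is hyperbolic on $\fa_p/\fh=T_p$, we have $\fa^0\subset\fh$. Hence $\zeta$ centralizes a Cartan subalgebra and is semisimple.

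Therefore $\fh$ is reductive in $\fa_p$ and acts completely reducibly on $T_p$. Its image is $\fg_1$, so $G(p)$ has trivial unipotent radical. By Proposition~\ref{prop_levi}, $E^s$ and $E^u$ are smooth on $U$. By Lemma~\ref{lemma_global} the weak bundles are smooth on $M$. So are their intersections $E^s$ and $E^u$ with $\ker\alpha$.
\end{proof}

\section{Exclusion of flat pairs}

\begin{proposition}\label{prop_noflat}
The geodesic flow of Theorem~\ref{thm_main} has no flat pair.
\end{proposition}

Suppose that $(J^s,J^u)$ is a flat pair over $U$. A large rectangle in one of its leaves would contradict Lemma~\ref{lemma_Delta}. The difficulty is that the rectangle may meet $M\setminus U$, where we have no structure. We cross this set by interpolation on a fine grid.

Put $J^{0u}=\R X\oplus J^u$. Each leaf of $J^s\oplus J^{0u}$ has local coordinates $(a,b,t)$, with $a$ and $b$ affine coordinates along $J^s$ and $J^u$ in the orbit space, such that
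$$
X=\partial_t,\qquad \alpha=dt+\Omega(a,db).
$$
Two such systems differ by an affine map. So these leaves carry an invariant flat connection for which $J^s$ and $J^{0u}$ are parallel.

Write the points of the total space of $J^s\oplus J^{0u}$ as $w=(q,\xi,\eta)$. Define vector fields $S$ and $Y$ on this space as follows. They move $q$ along the affine line with velocity $\xi$, respectively $\eta$, and they transport $(\xi,\eta)$ in parallel. These fields commute and are invariant under $DX^t$. Denote their local flows by $S^\tau$ and $Y^\sigma$. We lift everything to $S\widetilde N$.

Let $w=(q,\xi,\eta)$ with $\xi\in J^s$ and $\eta\in J^u$ nonzero, and put $\kappa=\Omega(\xi,\eta)$. Let $x(\tau)\in W^s(q)$ and $y(\sigma)\in W^u(q)$ be the base points of $S^\tau w$ and $Y^\sigma w$. The function $\alpha(\eta)$ equals $\kappa\tau$ at $S^\tau w$ and is constant along $Y$. Hence
\begin{equation}\label{eq_sides}
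S^\tau Y^\sigma w\text{ lies over }W^s(y(\sigma)),\qquad
Y^\sigma S^\tau w\text{ lies over }X^{\kappa\tau\sigma}W^u(x(\tau)).
\end{equation}
Fix a compact set $U_0\subset U$ with nonempty interior.

\begin{lemma}\label{lemma_typical}
One can choose $w$ with $\kappa\le0$, and a constant $C_1$, so that the following hold. The curves $x$ and $y$ are defined on $\R$, and $x([0,\infty))$ is unbounded in $W^s(q)$. For every $R$ and all small $\delta$, put $n=\lceil C_1|\log\delta|\rceil$. Then each interval of length $\delta$ in $[-R,R]$ contains parameters $\tau$ and $\sigma$ with $X^{-t}x(\tau)\in U_0$ and $X^{t'}y(\sigma)\in U_0$ for some $t,t'\in[n,2n]$.
\end{lemma}

We call such parameters \emph{good}.

\begin{proof}
Almost every $q$ visits $U_0$ at arbitrarily large positive and negative times. At a late visit $DX^t\xi$ is tiny, so its affine line is defined for a long time. This line also reaches a fixed distance from $X^tq$. Flowing back shows that $x$ is complete and unbounded in both directions. The same holds for $y$.

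Let $Z_n$ be the set of points whose backward orbit avoids $U_0$ during the times $[n,2n]$. A definite proportion of every unit stable disc enters $U_0$ in bounded backward time. By bounded distortion, $m(Z_n)\le Ce^{-cn}$. On a compact set of pairs $(q,\xi)$ whose affine lines are defined on $[-R,R]$, the time-$\tau$ maps have bounded Jacobians. By Fubini and Borel--Cantelli, for almost every $(q,\xi)$ and all large $n$, the set $\{\tau\in[-R,R]:x(\tau)\in Z_n\}$ has measure at most $e^{-cn/2}$. Argue in the same way for $(q,\eta)$, and take $C_1=3/c$. Finally replace $\eta$ by $-\eta$ if $\kappa>0$.
\end{proof}

Embed $M$ in a Euclidean space, and let $\chi(q,\xi,\eta)$ be the induced embedding of $TM\oplus TM$. The distance between two triples is the distance between their images under $\chi$ plus the distance between their base points in $S\widetilde N$.

\begin{lemma}\label{lemma_orbits}
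There are exponents $\beta,\beta_1,\beta_2,\dots$ such that the following holds for all $R,D,\eps>0$ and all small $\delta$. Let $\sigma\in[-R,R]$ be good and put $h(\tau)=S^\tau Y^\sigma w$. Then $h$ is defined on $[-R,R]$. Let $\mathcal I$ be an interval with $[-\eps,0]\subset\mathcal I\subset[-R,R]$ on which the base point of $h$ stays within weak-leaf distance $D$ of $y(\sigma)$. Call an $S$-orbit $h'$ \emph{close} to $h$ if $\dist(h'(\tau),h(\tau))\le\delta^{2\beta}$ for some $\tau\in\mathcal I$. Close orbits are defined on $\mathcal I$, and:
\begin{enumerate}
\item the distance between two close orbits varies on $\mathcal I$ by a factor of at most $\delta^{-\beta}$;
\item $\|\chi\circ h'\|_{C^k(\mathcal I)}\le C_k\delta^{-\beta}$ for all $k$;
\item $\|(Y^l\chi)\circ h'\|_{C^k(\mathcal I)}\le C_{k,l}\delta^{-\beta_l}$ for all $k,l$.
\end{enumerate}
The same holds with the roles of $S$ and $Y$ exchanged.
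\end{lemma}

\begin{proof}
Apply $DX^t$, where $t\in[n,2n]$ and $X^ty(\sigma)\in U_0$. Then $|\xi|$ becomes $o(1)$ and $|\eta|$ at most $e^{Ct}$. So the whole orbit segment lies over a fixed compact neighbourhood of $U_0$ in $U$. There $S$ is smooth and depends linearly on $\eta$. Hence the base curve has bounded derivatives, and the three estimates hold with losses $e^{Ct}$, $e^{Ct}$ and $e^{C(l+1)t}$. On the region in question $DX^{\pm t}$ has Lipschitz constant at most $e^{C't}$. Since $t=O(|\log\delta|)$, this proves the existence statements and (1).

By (1), the base curve of $h'$ is uniformly near that of $h$, so its leaf diameter is bounded. Lemma~\ref{lemma_tame} for the reversed flow, applied to this curve and to the sections $\xi$ and $\eta$, gives (2).

The components of $\chi$ have the form $f=f_0(q)+f_1(\xi)+f_2(\eta)$, where $f_0$ is a function and $f_1,f_2$ are $1$-forms. The number $Y^lf(h'(\tau))$ is a linear functional of the $l$-jet of $(f_0,f_1,f_2)$ at the base point. Since $Y$ is invariant, this functional is transported by the natural cocycle on $J^l(\R\oplus T^*M\oplus T^*M)^*$. Lemma~\ref{lemma_tame} for that cocycle gives (3).

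A $Y$-orbit lies over a curve $X^{\alpha(\eta)\sigma}c(\sigma)$, where $c$ lies in a strong unstable leaf and $\alpha(\eta)$ is bounded. This case is covered by the last sentence of Lemma~\ref{lemma_tame}.
\end{proof}

\begin{lemma}\label{lemma_rectangle}
If $x(\tau)^-\ne y(\sigma)^+$ on $[0,R]\times[0,1]$, then $\Delta(x(\tau),y(\sigma))=\kappa\tau\sigma$ on this rectangle.
\end{lemma}

\begin{proof}
The two sides through $q$ are compact subsets of $U$. So for some $\eps>0$ we have $S^\tau Y^\sigma w=Y^\sigma S^\tau w$ at all points of $[-\eps,R]\times[-\eps,1]$ with $\min(\tau,\sigma)\le\eps$.

For small $\delta$ choose good parameters $\tau_1<\tau_2<\cdots$ in $[-\eps,R]$ and $\sigma_1<\sigma_2<\cdots$ in $[-\eps,1]$. We take them $3\delta$-dense, with gaps between $\delta$ and $3\delta$. Put
$$
h_j(\tau)=S^\tau Y^{\sigma_j}w,\qquad v_i(\sigma)=Y^\sigma S^{\tau_i}w,\qquad e_{ij}=\dist(h_j(\tau_i),v_i(\sigma_j)).
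$$
If $e_{ij}$ is small, then by~\eqref{eq_sides} and the local product structure both base points are near $[x(\tau_i),y(\sigma_j)]$, within their respective leaves. So, letting $\delta\to0$, it suffices to prove that $e_{ij}\le\delta^{5\beta}$ for all $i,j$.

Suppose not, and let $(i_*,j_*)$ be a failure that is minimal for the product order. Then $\tau_{i_*},\sigma_{j_*}>\eps$. The constants below depend neither on $\delta$ nor on $(i_*,j_*)$.

\smallskip
\noindent{\bfseries Step 1: }{\it The grid lines stay bounded.}
By compactness, the leaf distances from $[x(\tau),y(\sigma)]$ to $y(\sigma)$ and to $x(\tau)$ are at most some $D-2$. Let $j\le j_*$. At the parameters $\tau_i$ with $i<i_*$, the base point of $h_j$ is within $D-1$ of $y(\sigma_j)$. Let $\mathcal I=[-\eps,\bar\tau]$ be the largest subinterval of $[-\eps,\tau_{i_*}]$ on which it stays within $D$.

By Lemma~\ref{lemma_orbits}(2) and the convexity inequality, the base point has speed $O(\delta^{-1/2})$ on $\mathcal I$. Between consecutive grid parameters it thus moves by $O(\delta^{1/2})$. So $\bar\tau=\tau_{i_*}$. Therefore Lemma~\ref{lemma_orbits} applies to $h_j$ on $[-\eps,\tau_{i_*}]$ for all $j\le j_*$. In the same way it applies to $v_i$ on $[-\eps,\sigma_{j_*}]$ for all $i\le i_*$.

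\smallskip
\noindent{\bfseries Step 2: }{\it Each cell closes to infinite order.}
Let $i<i_*$ and $j<j_*$. Put $p=h_j(\tau_i)$, $a=\tau_{i+1}-\tau_i$ and $b=\sigma_{j+1}-\sigma_j$. By minimality, the $Y$-orbit through $h_j(\tau_{i'})$ is close to $v_{i'}$ for every $i'\le i_*$. By minimality and Lemma~\ref{lemma_orbits}(1), the $S$-orbit through $Y^bp$ is close to $h_{j+1}$.

Consider the function $(Y^l\chi)\circ h_j$. By Lemma~\ref{lemma_orbits}(2) for $Y$-orbits, it is $O(\delta^{-\beta})$ at each $\tau_{i'}$, $i'\le i_*$. By Lemma~\ref{lemma_orbits}(3), each of its derivatives is $O(\delta^{-\beta_l})$. Apply~\eqref{eq_interp}, with an order at least $\max(k,2\beta_l)$, on an interval of length $\delta^{1/2}$. This gives
\begin{equation}\label{eq_mixed}
|S^kY^l\chi(p)|\le C_{k,l}\,\delta^{-\beta-k/2}\qquad\text{for all }k,l.
\end{equation}

Fix $K$. By Lemma~\ref{lemma_orbits}(2) and Taylor's formula,
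$$
\chi(Y^bS^ap)=\sum_{l<K}\frac{b^l}{l!}\,Y^l\chi(S^ap)+O(\delta^{K-\beta}).
$$
Using Lemma~\ref{lemma_orbits}(3), expand each $Y^l\chi(S^ap)$ in $a$ to an order greater than $K+\beta_l$. Then discard the terms of degree at least $K$ by~\eqref{eq_mixed}. We obtain
$$
\chi(Y^bS^ap)=\sum_{k,l<K}\frac{a^kb^l}{k!\,l!}\,S^kY^l\chi(p)+O(\delta^{K/2-\beta}).
$$
Expanding $\chi(S^aY^bp)$ first in $a$ and then in $b$ gives the same sum and the same error, because $S$ and $Y$ commute. Both base points are near that of $p$ in $S\widetilde N$. Since $K$ is arbitrary,
\begin{equation}\label{eq_cell}
\dist(Y^bS^ap,S^aY^bp)=O(\delta^K)\qquad\text{for every }K.
\end{equation}

\smallskip
\noindent{\bfseries Step 3: }{\it Summing over the cells.}
Fix $j<j_*$. By~\eqref{eq_cell}, the points $Y^bh_j(\tau_i)$, $i\le i_*$, form a pseudo-orbit of $S$ with jumps $O(\delta^K)$. It starts on $h_{j+1}$ and has $O(1/\delta)$ jumps. By Lemma~\ref{lemma_orbits}(1),
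$$
\dist\big(Y^bh_j(\tau_{i_*}),h_{j+1}(\tau_{i_*})\big)=O(\delta^{K-\beta-1}).
$$
So the points $h_j(\tau_{i_*})$, $j\le j_*$, form a pseudo-orbit of $Y$ that starts on $v_{i_*}$. The same estimate gives $e_{i_*j_*}=O(\delta^{K-2\beta-2})$. For $K>7\beta+2$ and small $\delta$ this contradicts the choice of $(i_*,j_*)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_noflat}]
The hypothesis of Lemma~\ref{lemma_rectangle} holds for small $R$. Suppose that it first fails at $R_*$, with $x(R_*)^-=y(\sigma)^+$. Then $\Delta(x(\tau),y(\sigma))=\kappa\tau\sigma$ stays bounded as $\tau\uparrow R_*$, contrary to Lemma~\ref{lemma_Delta}. So $\Delta(x(\tau),y(\sigma))=\kappa\tau\sigma\le0$ for all $\tau\ge0$ and $\sigma\in[0,1]$. Choose $\sigma$ with $y(\sigma)\ne q$. Since $x([0,\infty))$ is unbounded, this again contradicts Lemma~\ref{lemma_Delta}.
\end{proof}

\section{Proofs}

\subsection{Proof of Theorem~\ref{thm_flag}}

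Take a composition series of the $G(p)$-module $T_p$. It defines smooth invariant subbundles of $T$ over a large set. By Proposition~\ref{prop_levi}(2), their preimages in $TM$ form the required flag.

Conversely, suppose that the flag exists over $M$. Choose smooth metrics on the expanded quotients $F_i/F_{i-1}$, and let $\psi$ be the sum of their rates of volume expansion. Then $\psi$ is smooth and has the same integrals over periodic orbits as $\phi^u$. The Livshits theorem gives~\eqref{eq_hyp}. \qed

\subsection{Proof of Theorem~\ref{thm_main}}

Clearly (1) implies (2). For a locally symmetric flow $\phi^u$ is cohomologous to a constant, so (3) implies (1) by the Livshits theorem.

Assume (2). By Propositions~\ref{prop_dichotomy} and~\ref{prop_noflat}, $E^s$ and $E^u$ are smooth. Since $\dim N\ge3$, we have $\pi_1(SN)=\pi_1(N)$, so every finite cover of $SN$ is $SN'$ for a finite cover $N'$ of $N$. By Theorem~\ref{thm_BFL}, the flow of $X/(1+\theta(X))$ on some $SN'$ is smoothly conjugate to the geodesic flow of a locally symmetric space $N_0$.

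A closed geodesic $\gamma$ of $N'$ of length $\ell$ corresponds to a closed geodesic of $N_0$ of length $\ell+\int_\gamma\theta$. The reversed geodesic represents the inverse conjugacy class, and corresponds to one of length $\ell-\int_\gamma\theta$. In $N_0$ inverse classes have equal lengths, so $\int_\gamma\theta=0$. Every nontrivial class contains a closed geodesic, so $\theta$ is exact. The time change is then smoothly conjugate to the original flow. This proves (3).

Now let the metric be Riemannian and assume (3). We may take $N'$ and $N_0$ orientable. They are aspherical and have isomorphic fundamental groups, so they are homotopy equivalent. The conjugacy preserves the contact form, hence the volume. It also preserves the topological entropy, which equals the volume entropy because there are no conjugate points~\cite{FM}. Besson, Courtois and Gallot~\cite{BCG} proved that, in dimension at least three, a manifold homotopy equivalent to $N_0$ with the same volume and volume entropy is isometric to $N_0$. See~\cite{Rua} for the Cayley case. So $N$ is locally symmetric. Conversely, a locally symmetric metric with Anosov geodesic flow has negative curvature, and (3) holds. \qed

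\subsection{Proof of Corollary~\ref{cor_geo}}

Let the time change be generated by $X/\rho$ and have topological entropy $h$. Its invariant volume has maximal entropy exactly when $m$ is the equilibrium state of $-h\rho$ for $X^t$. Theorem~\ref{thm_main} then gives (3), and shows that $m$ is also the equilibrium state of $0$. So $\rho$ is cohomologous to a constant, and the transfer function is smooth by~\cite{LMM}. Hence the time change is smoothly conjugate to a constant rescaling of $X^t$. This proves (1).

For (2), note that the mean curvature of the unstable horospheres is cohomologous to $\phi^u$. So~\eqref{eq_hyp} holds, and Theorem~\ref{thm_main} applies. \qed

\subsection{Proof of Corollary~\ref{cor_irr}}

Assume~\eqref{eq_hyp}. The first nonzero quotient $F_1/F_0$ in Theorem~\ref{thm_flag} is an invariant subbundle of $E^s$ or of $E^u$. By assumption $F_1$ equals $E^{0s}$ or $E^{0u}$ over $U$, and Lemma~\ref{lemma_global} applies. The converse is the second part of Theorem~\ref{thm_flag}, for a flag of length two. \qed

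\appendix

\section{Two calculus lemmas}

\subsection{Transport along leaves}

\begin{proof}[Proof of Lemma~\ref{lemma_tame}]
Embed $M$ in a Euclidean space and $V$ in a trivial bundle. Extend $X^1$ and $\cA^1$ to a map $F$ and a matrix function $\mathsf A$, both smooth and compactly supported. Let $L\ge1$ bound $|DF|$ and $|\mathsf A|$.

Assume first that $t$ is an integer. Put $c_j=X^{-j}\circ c$ and $\bar c_j=c_j-c_j(0)$, so that $\|\bar c_j\|_0\le Ce^{-\lambda j}$. The $i$-th derivative of $c_{j-1}=F\circ c_j$ is $DF\cdot D^ic_j$ plus terms containing $l\ge2$ derivatives of $c_j$, of total order $i$. By the convexity inequality each such term is at most $C\|\bar c_j\|_0^{l-1}\|\bar c_j\|_i$. Therefore
$$
\|\bar c_{j-1}\|_k\le(L+Ce^{-\lambda j})\|\bar c_j\|_k.
$$
So $\|c_j\|_k\le CL^t$ for $0\le j\le t$.

By convexity and the chain rule, $\|\mathsf A\circ c_j\|_i\le CL^{ti/k}$ for $i\le k$. Now write
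$$
w=(\mathsf A\circ c_1)\cdots(\mathsf A\circ c_t)\,\cA^{-t}w.
$$
A derivative of order at most $k$ is a sum of at most $(t+1)^k$ terms, each with at most $k$ differentiated factors. Each term is at most $CL^{2t}\|\cA^{-t}w\|_k$. So we may take $\Lambda_1=2\log L+1$.

Non-integer $t$ and the function $\theta$ each add one composition with a fixed smooth map. It is estimated in the same way and changes only $C$.
\end{proof}

\subsection{The discrete Journ\'e lemma}

The proof is the compactness method familiar from Schauder estimates.

\begin{proof}[Proof of Lemma~\ref{lemma_journe}]
Write $B_r=B(z_0,r)$ and $\cG=\cG(\delta)$.

\smallskip
\noindent{\bfseries Step 1: }{\it One scale.}
We claim that there are $\vartheta,\eps,C_2>0$, depending only on $k$ and the foliations, with the following property. Suppose that $r\le\eps$ and $\delta\le\eps r$, that $|f|\le1$ on $\cG\cap B_r$, and that $r^k|D^kf|\le\eps$ along the plaques there. Then some polynomial $Q$ of degree less than $k$ satisfies
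$$
|Q|\le C_2\ \text{ on }B_r,\qquad |f-Q|\le\vartheta^{k-1/2}\ \text{ on }\cG\cap B_{\vartheta r}.
$$

Take a sequence of such data with $\eps\to0$, and rescale $B_r$ to the unit ball. Along a subsequence the plaques converge to two uniformly transverse families of parallel affine subspaces, and $\cG$ becomes dense. By~\eqref{eq_interp} the functions are uniformly Lipschitz along plaques in $B_{1/2}$. Two points $z,z'$ of $\cG\cap B_{1/10}$ are joined by at most three plaque segments, of total length $O(|z-z'|+\eps)$. So a subsequence converges uniformly on $B_{1/10}$ to a continuous function bounded by $1$.

The limit is a polynomial of degree less than $k$ on each subspace of both families. Hence on $B_{1/20}$ it is a polynomial of degree less than $2k$, with bounded coefficients. Its Taylor polynomial of degree $k-1$ approximates it within $C\vartheta^k$ on $B_\vartheta$. Fix $\vartheta<1/20$ with $C\vartheta^k\le\frac12\vartheta^{k-1/2}$. The claim follows by contradiction.

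\smallskip
\noindent{\bfseries Step 2: }{\it Iteration.}
Put $r_j=\vartheta^j\eta$, $E_j=A\vartheta^{j(k-1/2)}$ and $Q_0=0$. As long as $\delta\le\eps r_j$, we construct $Q_{j+1}$ with
$$
|Q_{j+1}-Q_j|\le C_2E_j\ \text{ on }B_{r_j},\qquad |f-Q_{j+1}|\le E_{j+1}\ \text{ on }\cG\cap B_{r_{j+1}}.
$$
The first bound makes the coefficients of $Q_{j+1}-Q_j$ at $z_0$ at most $CA\eta^{1-k}\vartheta^{j/2}$. So all polynomials constructed so far satisfy $\|Q_j\|_{C^k(B)}\le CA\eta^{1-k}$. Along plaques we then have
$$
r_j^k|D^k(f-Q_j)|\le CA\eta^{1-k}r_j^k\le C\eta E_j\le\eps E_j,
$$
provided $\eta$ is small. Step~1, applied to $(f-Q_j)/E_j$, gives $Q_{j+1}$.

Let $Q=Q_J$ be the last polynomial, so that $r_J<\delta/\eps$. For $j\le J$, on $\cG\cap B_{r_j}$ we have
$$
|f-Q|\le E_j+C\sum_{i\ge j}E_i(r_j/r_i)^{k-1}\le CE_j.
$$
This gives the stated bound.
\end{proof}

\begin{thebibliography}{DSLVY}

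\bibitem[BFL]{BFL} Y. Benoist, P. Foulon, F. Labourie, \emph{Flots d'Anosov \`a distributions stable et instable diff\'erentiables}, J. Amer. Math. Soc. 5 (1992), 33--74.

\bibitem[BCG]{BCG} G. Besson, G. Courtois, S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem[BH]{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[dlL]{dlL} R. de la Llave, \emph{Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. 150 (1992), 289--320.

\bibitem[LMM]{LMM} R. de la Llave, J. M. Marco, R. Moriy\'on, \emph{Canonical perturbation theory of Anosov systems and regularity results for the Livsic cohomology equation}, Ann. of Math. 123 (1986), 537--611.

\bibitem[DSLVY]{DSLVY} J. De Simoi, M. Leguil, K. Vinhage, Y. Yang, \emph{Entropy rigidity for 3D conservative Anosov flows and dispersing billiards}, Geom. Funct. Anal. 30 (2020), 1337--1369.

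\bibitem[Fer]{Fer} R. Feres, \emph{Dynamical systems and semisimple groups: an introduction}, Cambridge University Press, 1998.

\bibitem[FH]{FH} T. Fisher, B. Hasselblatt, \emph{Hyperbolic flows}, European Mathematical Society, 2019.

\bibitem[Fla]{Fla} L. Flaminio, \emph{Local entropy rigidity for hyperbolic manifolds}, Comm. Anal. Geom. 3 (1995), 555--596.

\bibitem[Fou]{Fou} P. Foulon, \emph{Entropy rigidity of Anosov flows in dimension three}, Ergodic Theory Dynam. Systems 21 (2001), 1101--1112.

\bibitem[FL]{FL} P. Foulon, F. Labourie, \emph{Sur les vari\'et\'es compactes asymptotiquement harmoniques}, Invent. Math. 109 (1992), 97--111.

\bibitem[FM]{FM} A. Freire, R. Ma\~n\'e, \emph{On the entropy of the geodesic flow in manifolds without conjugate points}, Invent. Math. 69 (1982), 375--392.

\bibitem[Gab]{Gab} O. Gabber, \emph{The integrability of the characteristic variety}, Amer. J. Math. 103 (1981), 445--468.

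\bibitem[Gog]{Gog} A. Gogolev, \emph{Higher-order asymptotic formulae for periodic orbits of 3-dimensional volume-preserving Anosov flows and the Foulon conjecture}, arXiv:2610.31823.

\bibitem[Gro]{Gro} M. Gromov, \emph{Rigid transformations groups}, in: G\'eom\'etrie diff\'erentielle (Paris, 1986), Hermann, 1988, 65--139.

\bibitem[Hum]{Hum} T. Humbert, \emph{Katok's entropy conjecture near real and complex hyperbolic metrics}, Duke Math. J. 175 (2026), 135--184.

\bibitem[Jou]{Jou} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988), 187--193.

\bibitem[Kat]{Kat} A. Katok, \emph{Entropy and closed geodesics}, Ergodic Theory Dynam. Systems 2 (1982), 339--365.

\bibitem[Kli]{Kli} W. Klingenberg, \emph{Riemannian manifolds with geodesic flow of Anosov type}, Ann. of Math. 99 (1974), 1--13.

\bibitem[Mos]{Mos} G. D. Mostow, \emph{Fully reducible subgroups of algebraic groups}, Amer. J. Math. 78 (1956), 200--221.

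\bibitem[OAI]{OAI} OpenAI, \emph{Entropy equality and local symmetry in negative curvature}, preprint, September 2026, github.com/openai/math.

\bibitem[PP]{PP} G. P. Paternain, M. Paternain, \emph{On Anosov energy levels of convex Hamiltonian systems}, Math. Z. 217 (1994), 367--376.

\bibitem[Rua]{Rua} Y. Ruan, \emph{The Cayley hyperbolic space and volume entropy rigidity}, Math. Z. 306 (2024).

\end{thebibliography}

\end{document}
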